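\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newcommand{\B}{\mathbb B}
\newcommand{\Co}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\dd}{\mathsf d}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sr}{sr}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Proposition}[Th]{Proposition}
\newtheorem*{Problem}{Problem}

\begin{document}

\title[Stable Rank of the Drury--Arveson Multiplier Algebra]{The Bass Stable Rank and the Maximal Ideal Space of the Multiplier Algebra of the Drury--Arveson Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Drury--Arveson space, Bass stable rank, maximal ideal space, covering dimension}
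\subjclass[2020]{Primary 46J15. Secondary 46E22, 19B10, 32A38}

\begin{abstract}
We prove that the multiplier algebra of the Drury--Arveson space on the unit ball of $\Co^d$ has Bass stable rank $\lfloor d/2\rfloor+1$, and that its maximal ideal space has covering dimension $2d$. For $d=1$ these are the theorems of Treil and Su\'arez on $H^\infty$. We also describe the functions on the ball that extend continuously to the maximal ideal space.
\end{abstract}

\maketitle

\section{Formulation of Main Results}
\subsection{}
Let $\B$ be the open unit ball of $\Co^d$. The {\em Drury--Arveson space} $H=H^2_d$ is the Hilbert space of holomorphic functions on $\B$ with reproducing kernel
\[
k(z,w)=k_w(z)=\frac1{1-\langle z,w\rangle}.
\]
By $\M$ we denote its multiplier algebra and by $X$ the maximal ideal space of $\M$. For $d=1$ we have $\M=H^\infty$. Costea, Sawyer and Wick \cite{CSW} extended Carleson's corona theorem to all $d$: the ball $\B$ is dense in $X$.

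A tuple of elements of a commutative unital ring $A$ is {\em unimodular} if it generates the unit ideal. A unimodular tuple $(f_1,\dots,f_n,g)$ is {\em reducible} if $(f_1+h_1g,\dots,f_n+h_ng)$ is unimodular for some $h_j\in A$. The {\em Bass stable rank} $\sr A$ is the least $n$ such that all unimodular $(n+1)$-tuples are reducible.

The disk algebra has stable rank one \cite{JMW}, and the ball algebra has stable rank $\lfloor d/2\rfloor+1$ \cite{CS2}. The maximal ideal spaces of these algebras are closed balls. For $H^\infty$, Treil \cite{T} strengthened the corona theorem by showing that $\sr H^\infty=1$, and Su\'arez \cite{S1} proved that the maximal ideal space has covering dimension two. Together with \cite{CSW} this raises the following question.

\begin{Problem}
Are $\sr\M$ and $\dim X$ finite for $d\ge2$? If so, what are their values?
\end{Problem}

We know of no earlier upper bound for either number. We determine both.

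\begin{Th}\label{main}
$\sr\M=\lfloor d/2\rfloor+1$.
\end{Th}

By \cite{CSW} this can be restated as follows.

\begin{Cor}
Let $n>d/2$, $f\in\M^n$, $g\in\M$ and $\inf_\B(|f|+|g|)>0$. Then $\inf_\B|f+gh|>0$ for some $h\in\M^n$. For $1\le n\le d/2$ the statement is false.
\end{Cor}

\begin{Th}\label{dim}
The covering dimension of $X$ is $2d$.
\end{Th}

In view of \cite{T} and \cite{S1} we assume from now on that $d\ge2$.

\subsection{}
Both theorems rest on a description of $C(X)$. For $d=1$ descriptions of a different form were given by Bishop \cite{Bi}. We write $a\preceq z$ if $a$ lies on the segment $[0,z]$, and $\osc_EF$ for the diameter of $F(E)$.

\begin{Th}\label{cont}
A bounded function $v:\B\to\Co$ extends continuously to $X$ if and only if
\begin{itemize}
\item[(1)] $v$ is uniformly continuous in the Bergman metric, and
\item[(2)] for every $\varepsilon>0$ there are a finite tuple $F$ of multipliers and $\varepsilon'>0$ such that $|v(z)-v(a)|\le\varepsilon$ whenever $a\preceq z$ and $\osc_{[a,z]}F\le\varepsilon'$.
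\end{itemize}
\end{Th}

For $H^\infty$ the set of trivial Gleason parts is totally disconnected \cite{S2}. Brudnyi \cite{Br} used this to split a global problem into a problem on a zero-dimensional set and Runge-type problems near interpolating sequences. We use a splitting of the same kind. With the help of Theorem \ref{cont} we approximate $X$ by a complex which is at most three-dimensional outside a neighbourhood of an interpolating sequence (Theorem \ref{complex}). On such a neighbourhood we prove a uniform version of the Andreotti--Frankel theorem (Section \ref{AF}). The three-dimensional part causes no obstruction, because $\Co^n\setminus\{0\}$ is $2$-connected for $n\ge2$.

\section{Preliminary Results}
\subsection{Geometry of the ball}
For the basic facts see \cite{Ru}. Let $\beta$ be the Bergman distance, normalized so that
\[
s(z):=\beta(0,z)=\log\frac{1+|z|}{1-|z|}.
\]
Its curvature lies in $[-1,-\frac14]$. Convexity and diameters of subsets of $\B$, and the norm $|\nabla F|$ of a differential, refer to $\beta$. The closed ball of radius $R$ about $a$ is $D(a,R)$, and $\varphi_a$ is the involutive automorphism exchanging $0$ and $a$. Bounded holomorphic functions are $\beta$-Lipschitz. Positive pluriharmonic functions satisfy Harnack's inequality on $D(a,R)$ with a constant depending only on $R$.

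We set $\delta(z):=1-|z|\asymp e^{-s(z)}$ and $\rho(z,w):=|1-\langle z,w\rangle|$. On $\overline\B$ the function $\rho^{1/2}$ satisfies the triangle inequality, and
\begin{equation}\label{rho}
\delta(z)\le\rho(z,w)\le2\rho(a,w)\qquad\text{for } a\preceq z .
\end{equation}
On the unit sphere we use the metric $\sigma:=\rho^{1/2}$. For $|x|=1$ let $x(s):=\tanh(s/2)\,x$. From the formula for $1-|\varphi_a(z)|^2$ one gets
\begin{equation}\label{hor}
\beta(x(s),y(s))\le3e^{s/2}\sigma(x,y),\qquad
\sigma(x,y)^2\sinh^2\frac s2\le\sinh\frac{\beta(x(s),y(s))}2 .
\end{equation}
Let $\pi_s$ be the radial retraction of $\B$ onto $D(0,s)$, with $\pi_s:=0$ for $s\le0$. It is $1$-Lipschitz, and its differential at a point $u$ with $s(u)>s$ has norm at most $e^{(s-s(u))/2}$.

\subsection{Multipliers}
The multiplier norm is invariant under automorphisms of $\B$, and the coordinate functions form a contractive row. Besides \cite{CSW} we use three theorems.

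\begin{itemize}
\item[(A)] (Hartz \cite{H}.) A sequence of multipliers which is bounded as a column is bounded as a row, with the same bound. Hence, if the column $(\Theta_i)$ has norm at most $C$ and $\|m_i\|_\M\le1$, then $\|\sum\Theta_i^2m_i\|_\M\le C^2$.
\item[(B)] (Aleman, Hartz, McCarthy and Richter \cite{AHMR2}.) If $Z\subset\B$ is $\beta$-separated and
\begin{equation}\label{carl}
\sum_{b\in Z}\delta(b)|h(b)|^2\le C\|h\|^2,\qquad h\in H,
\end{equation}
then every bounded function on $Z$ is the restriction of a multiplier.
\item[(C)] (Corach and Su\'arez \cite{CS1}; see also \cite{MR}.) A unimodular tuple $(f,g)\in\M^n\times\M$ is reducible if and only if the restriction of $f$ to $\{\xi\in X\,;\,g(\xi)=0\}$ extends to a continuous map $X\to\Co^n\setminus\{0\}$.
\end{itemize}

A holomorphic function $W$ on $\B$ is {\em accretive} if the kernel $(W(z)+\overline{W(w)})k(z,w)$ is positive semidefinite, that is, if $(1-W)/(1+W)$ is a contractive multiplier. By von Neumann's inequality, $e^{-W}$ and $1/(1+W)$ are then contractive multipliers. If, moreover, $\re W>0$ and $\psi$ is a bounded $\ell^2$-valued holomorphic function on the right half-plane, then $\psi\circ W$ is a bounded column of multipliers.

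\subsection{Potentials}
For a measure $\nu$ on $\overline\B$ let $K\nu:=\int k_w\,d\nu(w)$. If $\nu\ge0$, then $K\nu$ is accretive, since each $\langle\cdot,w\rangle$ is a contractive multiplier. A positive measure with finite support in $\B$ will be called {\em discrete}. By $\cP$ we denote the closure in $H$ of the set of $K\nu$ with $\nu$ discrete. It is a weakly closed cone, and each $P\in\cP$ equals $K\mu$ for a positive measure $\mu$ on $\overline\B$ of mass $P(0)$. As in \cite{ARS} and \cite{CH}, we rely on the identity $\|K\nu\|^2=\iint\re k\,d\nu\,d\nu$ for real $\nu$ and on the positivity of $\re k$.

\begin{Lm}\label{lift}
Let $\nu=\sum m_j\delta_{w_j}$ be discrete and $\nu'=\sum m_j\delta_{a_j}$.
\begin{itemize}
\item[(1)] $\|K(\psi\nu)\|\le2\|K(|\psi|\nu)\|$ for every complex $\psi$. Hence $\int|h|\,d\nu\le2\|h\|\,\|K\nu\|$ for $h\in H$.
\item[(2)] If $a_j\preceq w_j$ for all $j$, then $\|K\nu'\|\le4\|K\nu\|$.
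\item[(3)] If $\beta(a_j,w_j)\le R$ for all $j$, then $\|K\nu'\|\le C(R)\|K\nu\|$.
\end{itemize}
\end{Lm}
\begin{proof}
For (1) split $\psi$ into real and imaginary parts. Part (3) is Harnack's inequality. For (2) let $|a_i|\le|a_j|$ and $\zeta=\langle a_i,w_j\rangle$. Then $\langle a_i,a_j\rangle=t\zeta$ with $|\zeta|\le t\le1$, so Harnack's inequality in the disk gives $\re k(a_i,a_j)\le2\re k(a_i,w_j)$. Therefore $\|K\nu'\|^2\le4\re\langle K\nu,K\nu'\rangle$.
\end{proof}

\begin{Lm}\label{major}
Let $u:\B\to[0,\infty)$ satisfy $\int u\,d\nu\le A\|K\nu\|$ for all discrete $\nu$. Then $u\le\re P$ for some $P\in\cP$ with $\|P\|\le A$.
\end{Lm}
\begin{proof}
Minimize $\|K\nu\|^2-2\int u\,d\nu$ over positive measures on a finite set $E$. A minimizer satisfies $\re K\nu\ge u$ on $E$, with equality on its support. So $\|K\nu\|^2=\int u\,d\nu\le A\|K\nu\|$. Take a weak cluster point as $E$ increases.
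\end{proof}

For $u=1$ the minimizer $\nu$ is the {\em equilibrium measure} of $E$. Its mass is $\operatorname{cap}E:=\|K\nu\|^2\le1$. Since $\re K\nu=1$ on the support, the Schur test and duality give
\begin{equation}\label{schur}
\|K(\psi\nu)\|^2\le2\int|\psi|^2d\nu,\qquad\int|h|^2d\nu\le2\|h\|^2 .
\end{equation}
For arbitrary $E\subset\B$ we define $\operatorname{cap}E$ as the supremum over finite subsets. Every discrete $\nu'$ on $E$ has mass at most $(\operatorname{cap}E)^{1/2}\|K\nu'\|$.

A subset of $\B$ is a {\em Carleson set} if it lies within bounded distance of a separated set satisfying \eqref{carl}. By duality, \eqref{carl} is equivalent to
\[
\Bigl\|\sum w_b\delta(b)k_b\Bigr\|^2\le C'\sum w_b^2\delta(b)\qquad\text{for } w_b\ge0 .
\]
So Lemma \ref{lift} shows that every separated subset of a Carleson set satisfies \eqref{carl}, and that finite unions of Carleson sets are Carleson. Taking $h=k_w$ in \eqref{carl} we obtain
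\begin{equation}\label{pack}
\sum_{b\in Z}\delta(\varphi_w(b))\asymp\sum_{b\in Z}\frac{\delta(b)\delta(w)}{\rho(b,w)^2}\lesssim1,\qquad w\in\B .
\end{equation}

\section{Bessel-type Lemma}\label{bes}
Fix $F\in\M^N$ and $\eta>0$. The constants in this section depend only on $d$, $N$, $\eta$, the number $\gamma$ chosen below, and an upper bound for the multiplier norms of the components of $F$.

\subsection{Stopping surfaces}
We measure the oscillation of $F$ along radii by the truncated variation
\[
\tau(z):=\frac1\eta\sup\Bigl\{\sum_{j=1}^m\bigl(|F(z_j)-F(z_{j-1})|-\eta\bigr)_+\,;\ z_0\preceq\dots\preceq z_m\preceq z\Bigr\}.
\]

\begin{Lm}\label{tau}
Let $a\preceq z$.
\begin{itemize}
\item[(1)] $\tau(a)\le\tau(z)$ and $\osc_{[a,z]}F\le\eta(1+\tau(z)-\tau(a))$.
\item[(2)] If $\osc_{[a,z]}F\le\eta$, then $\tau(z)-\tau(a)\le\eta^{-1}\osc_{[a,z]}F$.
\item[(3)] $|\tau(x(s))-\tau(y(s))|\le C_1e^{s/2}\sigma(x,y)$, and $\tau$ is $\beta$-uniformly continuous.
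\end{itemize}
\end{Lm}
\begin{proof}
For (1) append two points of $[a,z]$ to a chain in $[0,a]$. In (2) the links of a chain lying in $[a,z]$ contribute nothing, and at most one link straddles $a$. For (3) consider a chain $x(s_j)$, $s_j\le s$. The links with nonzero contribution have $s_j-s_{j-1}\gtrsim1$. By \eqref{hor}, replacing $x$ by $y$ changes such a contribution by at most $Ce^{s_j/2}\sigma(x,y)$, and we sum a geometric series. Uniform continuity follows from this, (2) and \eqref{hor}, since $\tau$ vanishes on a fixed neighbourhood of $0$.
\end{proof}

Let $L:=\max(1,10C_1)$. For integers $\lambda\ge0$ and $|x|=1$ define
\[
\ell_\lambda(x):=\inf\{e^{-s/2}+L\sigma(x,y)\,;\ \tau(y(s))\le\lambda\}.
\]
These functions are $L$-Lipschitz and decrease with $\lambda$. On $O_\lambda:=\{\ell_\lambda>0\}$ we set
\[
s_\lambda(x):=-2\log\ell_\lambda(x),\qquad p_\lambda(x):=x(s_\lambda(x)).
\]
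If $e^{-s/2}<\ell_\lambda(x)$, then $\tau(x(s))>\lambda$. If $e^{-s/2}>\ell_\lambda(x)$, there is $y$ with $\tau(y(s))\le\lambda$ and $L\sigma(x,y)<e^{-s/2}$, so $\tau(x(s))\le\lambda+\frac1{10}$. Thus
\begin{equation}\label{surf}
\lambda\le\tau(p_\lambda(x))\le\lambda+\tfrac1{10},
\end{equation}
and $\tau(x(s))>\lambda+\frac1{10}$ implies $x\in O_\lambda$ and $s>s_\lambda(x)$.

Fix $\gamma\in(0,\frac1{20}]$ so small that $|\tau(z)-\tau(w)|\le\frac1{10}$ for $\beta(z,w)\le2\gamma$. Let $\N\ni0$ be a maximal $\gamma$-separated subset of $\B$. For $i=(a_i,\lambda_i)$ with $a_i\in\N$ and $\lambda_i\ge0$ we set
\[
E_i:=\{z=x(s)\,;\ \lambda_i+1\le\tau(z)\le\lambda_i+2,\ \ \beta(p_{\lambda_i}(x),a_i)\le\gamma\}.
\]
Let $I$ consist of all $i$ with $E_i\ne\emptyset$ and of one more index $o$, for which $a_o:=0$ and $E_o:=\{0\}$. We write $c_i:=\operatorname{cap}E_i$.

\subsection{Almost orthogonality}
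\begin{Lm}\label{bessel}
If $\nu_i$ are finitely many discrete measures, $\nu_i$ being supported in $E_i$, then
$\|\sum K\nu_i\|^2\lesssim\sum\|K\nu_i\|^2$.
\end{Lm}
\begin{proof}
We may omit the index $o$. Let $M$ be large. Call $i$ and $j$ {\em close} if $\rho(z,z')\le M\min(\delta(a_i),\delta(a_j))$ for some $z=x(s)\in E_i$ and $z'=x'(s')\in E_j$. In this case $\delta(z)$, $\delta(z')$ and $\sigma(x,x')^2$ are at most $4M\min(\delta(a_i),\delta(a_j))$. So $[0,z']$ passes within distance $C(M)$ of $a_i$, and $[0,z]$ within distance $C(M)$ of $a_j$. Hence $|\lambda_i-\lambda_j|\le C(M)$. If also $\lambda_i=\lambda_j=\lambda$, the Lipschitz property makes $\ell_\lambda(x)$ and $\ell_\lambda(x')$ comparable, so $\beta(a_i,a_j)\le C(M)$. Therefore $I$ splits into $C(M)$ classes without close pairs of distinct indices. It suffices to treat one class.

Let $\nu=\sum\nu_i$. By \eqref{surf} and Lemma \ref{tau}(2), for each atom $z=x(s)$ of $\nu_i$ there is $z^\flat\in[p_{\lambda_i}(x),z]$ with $|F(z)-F(z^\flat)|\ge\eta/4$. For real $\psi$ with $|\psi|\le1$ set
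\[
G_\psi:=\int\psi(z)(k_z-k_{z^\flat})\,d\nu(z).
\]
For $h\in H$ we have
\[
\tfrac\eta4|h(z)|\le|(Fh)(z)-(Fh)(z^\flat)|+|F(z^\flat)|\,|h(z)-h(z^\flat)|.
\]
Hence $\int|h|\,d\nu\lesssim\|h\|\sup_\psi\|G_\psi\|$. Taking $h=K\nu$ we get
\begin{equation}\label{absorb}
\|K\nu\|\lesssim\sup_\psi\|G_\psi\|.
\end{equation}

Expand $\|G_\psi\|^2$ over pairs $(i,j)$. By Lemma \ref{lift} the diagonal terms contribute $\lesssim\sum\|K\nu_i\|^2$. For $z\in E_i$ let $z^\sharp\preceq z$ be the point with $\delta(z^\sharp)=\min(1,M\delta(a_i))$. Suppose $i\ne j$, $\delta(a_i)\le\delta(a_j)$, $z'\in E_j$, and $w$ is $z'$ or $z'^\flat$. Then $M\delta(a_i)<\rho(z,z')\le\min(2,2\rho(z,w))$. So $\rho(z^\sharp,w)\le3\rho(z,w)$ and
\[
|k(z,w)-k(z^\flat,w)|\lesssim\frac{\delta(a_i)}{\rho(z,w)^2}\lesssim\frac{\delta(z^\sharp)}{M\rho(z^\sharp,w)^2}\le\frac1M\re k(z^\sharp,w).
\]
By Lemma \ref{lift}(2) the off-diagonal terms contribute $\lesssim M^{-1}\|K\nu\|^2$. The constants here and in \eqref{absorb} do not depend on $M$, so for large $M$ this term can be absorbed.
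\end{proof}

\begin{Lm}\label{pot}
\begin{itemize}
\item[(1)] $\sum c_i|h(a_i)|^2\lesssim\|h\|^2$ for $h\in H$.
\item[(2)] There are $P_i\in\cP$ and $V_i\in H$, with $P_o=1$, such that $\re P_i\ge1$ on $E_i$, $P_i(0)\le c_i$, and for all $h\in\M$ and $w_i\ge0$
\[
\|P_ih\|^2\le\re\langle V_ih,h\rangle,\qquad\Bigl\|\sum w_iV_i\Bigr\|^2\lesssim\sum c_iw_i^2 .
\]
\end{itemize}
\end{Lm}
\begin{proof}
We may replace each $E_i$ by a finite subset, since the assertions pass to weak cluster points as these subsets increase. Let $\nu_i$ be the equilibrium measures. Lemmas \ref{lift} and \ref{bessel} give
\[
\Bigl\|\sum w_ic_ik_{a_i}\Bigr\|^2\lesssim\Bigl\|\sum w_iK\nu_i\Bigr\|^2\lesssim\sum c_iw_i^2,
\]
and (1) follows by duality.

Set $P_i:=K\nu_i$ and $V_i:=2K(\overline{P_i}\,\nu_i)$. By \eqref{schur}, $\|K(|P_i|\nu_i)\|^2\le4c_i$. The second inequality in (2) now follows from Lemmas \ref{lift}(1) and \ref{bessel}.

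The first inequality is a known property of the Sarason function \cite{AHMR1}; we recall its proof. Dropping the index, we have $V(z)=2\langle P,k_zP\rangle$. Let $S(z,w):=\langle k_wP,k_zP\rangle$. Since $k_w-1=\sum\bar w_jz_jk_w$ and the coordinates form a contractive row, the kernel
\[
\langle z,w\rangle S(z,w)-\langle(k_w-1)P,(k_z-1)P\rangle
\]
is positive semidefinite. It equals $\frac12(V(z)+\overline{V(w)})-\|P\|^2-(1-\langle z,w\rangle)S(z,w)$. Adding $\|P\|^2$ and multiplying by $k$, we get the inequality for all $h$ in the span of the kernels. It holds for all $h$ because $P$ and $V$ are multipliers.
\end{proof}

\begin{Cor}\label{grad}
For every $F\in\M^N$ and $c>0$ the set $\{|\nabla F|\ge c\}$ is Carleson.
\end{Cor}
\begin{proof}
If $|\nabla F(w)|\ge c$, then $|F(w)-F(w')|\ge c'$ for some $w'\in D(w,1)$, with $c'>0$ independent of $w$. For a large fixed $R$ the values of $F$ at $\pi_{s(w)-R}w$ and $\pi_{s(w)-R}w'$ differ by less than $c'/3$. So $F$ oscillates by at least $c'/3$ on a radial segment contained in $D(w,R+2)$. Take $\eta=c'/12$. Then $\tau$ increases by at least $3$ on this segment, which therefore contains a point $p_{\lambda_i}(x)\in D(a_i,\gamma)$ and a point $z\in E_i$ for some $i$. Hence $c_i\ge1/k(z,z)\gtrsim\delta(a_i)$, and Lemma \ref{pot}(1) applies.
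\end{proof}

\section{Proof of Theorem \ref{cont}}
If $v\in C(X)$ and $\varepsilon>0$, then by compactness there are a tuple $F$ and $\varepsilon'>0$ such that $|F(z)-F(w)|\le\varepsilon'$ implies $|v(z)-v(w)|\le\varepsilon$. This gives (1) and (2).

Conversely, let $v$ satisfy (1) and (2). Let $z_\alpha$ and $z'_\alpha$ be nets in $\B$ converging to the same point of $X$. We fix an ultrafilter containing the tails of the index set, take all limits along it, and suppress $\alpha$. Inequalities are meant to hold on a member of the ultrafilter. Since $\B$ is dense in $X$, it suffices to prove that $|\lim v(z)-\lim v(z')|\le5\varepsilon$ for every $\varepsilon>0$.

By Lemma \ref{tau}(1) we can choose $F$, $\eta$ and $\gamma$ in Section \ref{bes} so that
\begin{equation}\label{vosc}
|v(u)-v(w)|\le\varepsilon\quad\text{if }\beta(u,w)\le2\gamma,\ \text{ or if }u\preceq w\text{ and }\tau(w)-\tau(u)\le6 .
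\end{equation}

\subsection{A weight}
For $h\in H$ set
\[
h^*(u):=\max_{[0,u]}|h|,\qquad Th(u):=\Bigl(\sum_{E_i\cap[0,u]\ne\emptyset}|h(a_i)|^2\Bigr)^{1/2}.
\]

\begin{Lm}\label{weight}
There are $W\in\cP$ with $\re W\ge1$ and $G\in H$ such that, with $w_i:=\re W(a_i)$,
\[
W^*+TW+|G|\lesssim\re W,\qquad\sum w_i\|P_ih\|^2\le\re\langle Gh,h\rangle\quad(h\in\M).
\]
\end{Lm}
\begin{proof}
Let $\nu$ be discrete. Lemma \ref{lift} gives $\int h^*d\nu\le8\|h\|\,\|K\nu\|$. Write $Th=\sum|h(a_i)|\psi_i$, where $\psi_i\ge0$, $\sum\psi_i^2\le1$, and $\psi_i(u)=0$ unless $[0,u]$ meets $E_i$. Moving $\psi_i\nu$ radially into $E_i$ we get $\int\psi_i\,d\nu\le4c_i^{1/2}\|K(\psi_i\nu)\|$. Since $\re k>0$, we have $\sum\|K(\psi_i\nu)\|^2\le\|K\nu\|^2$. So $\int Th\,d\nu\lesssim\|h\|\,\|K\nu\|$ by Lemma \ref{pot}(1).

We now use Rubio de Francia's iteration. Let $h_0:=1$. Given $h_m\in\cP$, put $g_m:=\sum_i\re h_m(a_i)V_i$; then $\|g_m\|\lesssim\|h_m\|$ by Lemma \ref{pot}. For a suitable constant $A$, Lemma \ref{major} provides $h_{m+1}\in\cP$ with
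\[
h_m^*+Th_m+|g_m|\le A\re h_{m+1},\qquad\|h_{m+1}\|\le\tfrac12\|h_m\|.
\]
Take $W:=\sum h_m$ and $G:=\sum g_m=\sum w_iV_i$.
\end{proof}

\begin{Lm}\label{shell}
There are nets of integers $n$, $n'$ with $\re W(z)\asymp2^n$ and $\re W(z')\asymp2^{n'}$ such that $\lim m_n(z)=\lim m_{n'}(z')$ for every bounded sequence $(m_j)_{j\in\mathbb Z}$ in $\M$.
\end{Lm}
\begin{proof}
Let $\psi(\zeta):=\zeta/(1+\zeta)^2$, so that $|\psi(\zeta)|\asymp\min(|\zeta|,|\zeta|^{-1})$ for $\re\zeta>0$. The column $(\psi(2^{-j}W))_j$ is bounded. By (A), for every $\Lambda\subset\mathbb Z$ the function $\sum_{j\in\Lambda}\psi(2^{-j}W)^2m_j$ is a multiplier. So it has the same limit along $z$ and $z'$.

Let $n:=\lfloor\log_2|W(z)|\rfloor$, and let $\Lambda_r$ be the residue class modulo $r!$ that contains $n$ on a member of the ultrafilter. Taking $m_j=1$ and $r$ large, we see that $\Lambda_r$ contains an integer $n'$ with $|n'-\log_2|W(z')||\le C$, where $C$ does not depend on $r$. Since the classes $\Lambda_r$ decrease, $n'$ is independent of large $r$. Letting $r\to\infty$ we obtain
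\[
\lim\psi(2^{-n}W(z))^2m_n(z)=\lim\psi(2^{-n'}W(z'))^2m_{n'}(z').
\]
Divide by the same equality for $m_j=1$.
\end{proof}

For $u=x(s)$ with $\tau(u)\ge1$ let $\lambda=\lfloor\tau(u)\rfloor-1$ and $p(u):=p_\lambda(x)$, and choose $i(u)=(a,\lambda)$ with $u\in E_{i(u)}$. For $\tau(u)<1$ let $p(u):=0$ and $i(u):=o$. In both cases
\[
p(u)\preceq u,\quad\tau(p(u))\ge\tau(u)-2,\quad\beta(p(u),a_{i(u)})\le\gamma,\quad|P_{i(u)}(u)|\ge1 .
\]
We distinguish two cases.

\subsection{First case: $2^{-n}w_{i(z)}$ or $2^{-n'}w_{i(z')}$ does not tend to zero}
By symmetry assume that the first does not. For $\kappa>0$ let
\[
I_j:=\{i\,;\,w_i\ge\kappa2^j\},\qquad\Theta_{j,i}:=\frac{P_i}{1+2^{-j}G}.
\]
The function $G$ is accretive by Lemma \ref{weight}. For $h\in\M$ and $h'=h/(1+2^{-j}G)\in\M$ we have
\[
\kappa\sum_{i\in I_j}\|\Theta_{j,i}h\|^2\le\re\langle2^{-j}Gh',h'\rangle\le\tfrac14\|h\|^2 .
\]
So the columns $(\Theta_{j,i})_{i\in I_j}$ are uniformly bounded.

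We say that a net of indices $i\in I_n$ is {\em seen from} $z$ if $\lim\Theta_{n,i}(z)\ne0$ and $\lim\beta(a_i,[0,z])\le\gamma$. The definition for $z'$ is the same, with $n'$ in place of $n$. Since $|G(z)|\lesssim2^n$, the net $i(z)$ is seen from $z$ as soon as it lies in $I_n$, and likewise for $z'$.

If $i$ is seen from $z$, then
\begin{equation}\label{window}
\tau(z)-C(\kappa)\le\tau(a_i)\le\tau(z)+\tfrac1{10}.
\end{equation}
Indeed, take $b\preceq z$ with $\beta(a_i,b)\le2\gamma$. Then $\re W\gtrsim\kappa2^n$ on $[b,z]$, because $W^*\lesssim\re W$. So every integer $\lambda$ with $\tau(b)<\lambda\le\tau(z)-1$ contributes a term $\gtrsim\kappa^24^n$ to $TW(z)^2\lesssim4^n$. The same holds for $z'$.

\begin{Lm}\label{match}
Let $M>0$, and let $i$ be seen from $z$. Then there is $i'$ seen from $z'$ such that
\[
\lim v(a_i)=\lim v(a_{i'}),\qquad\lim e^{\sqrt{-1}\,\tau(a_i)/M}=\lim e^{\sqrt{-1}\,\tau(a_{i'})/M}.
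\]
The roles of $z$ and $z'$ may be exchanged.
\end{Lm}
\begin{proof}
For $l\in I_j$ consider the tuple of multipliers
\[
\xi_{j,l}:=\Theta_{j,l}\cdot\bigl(1,\ \varphi_{a_l},\ a_l,\ v(a_l),\ e^{\sqrt{-1}\,\tau(a_l)/M}\bigr).
\]
Let $\Sigma$ be the set of limits of $\xi_{n,l}(z)$ over all nets $l\in I_n$, and define $\Sigma'$ in the same way for $z'$. Since $\sum_l|\xi_{j,l}|^2$ is uniformly bounded, these sets have finitely many points outside each neighbourhood of $0$.

Suppose that $\xi:=\lim\xi_{n,i}(z)\notin\Sigma'$. Choose a polynomial $q$ with $q(0)=0$, $q(\xi)=1$ and $|q|\le\frac12$ on $(\Sigma\cup\Sigma')\setminus\{\xi\}$. (Multiply a high power of a linear form by a polynomial vanishing at finitely many points.) By (A), for each $r\ge2$ the functions $m_j=\sum_{l\in I_j}q(\xi_{j,l})^r$ form a bounded sequence in $\M$. As $r\to\infty$, the number $\lim m_n(z)$ tends to a positive integer, while $\lim m_{n'}(z')$ tends to $0$. This contradicts Lemma \ref{shell}.

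Thus $\xi=\lim\xi_{n',i'}(z')$ for some $i'$. Now $\beta(a,[0,u])$ is the distance from $0$ to the geodesic joining $a$ and $\varphi_a(u)$. This distance is a continuous $[0,\infty]$-valued function of the two endpoints in $\overline\B$. Hence $i'$ is seen from $z'$.
\end{proof}

For small $\kappa$ the net $i:=i(z)$ is seen from $z$, so some $j'$ is seen from $z'$. We may assume that $\tau(a_{j'})\ge\tau(z')-3$. Indeed, otherwise $a_{j'}$ lies within $2\gamma$ of $[0,p(z')]$, so $w_{i(z')}\gtrsim w_{j'}$, and after decreasing $\kappa$ we can take $j'=i(z')$.

Apply Lemma \ref{match} with $M=C(\kappa)+1$ to $i$ and to $j'$. We get $i'$ seen from $z'$ and $j$ seen from $z$. By \eqref{window}, the differences $\tau(a_i)-\tau(a_j)$ and $\tau(a_{i'})-\tau(a_{j'})$ lie in $[-M,M]$, so they have the same limit. The first is at least $-2.2$. Hence $\tau(a_{i'})\ge\tau(z')-5.3$. By \eqref{vosc},
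\[
|v(z)-v(a_i)|\le2\varepsilon,\qquad|v(z')-v(a_{i'})|\le2\varepsilon .
\]
So $|\lim v(z)-\lim v(z')|\le4\varepsilon$.

\subsection{Second case: both ratios tend to zero}
Then $2^{-n}W^*(p(z))$ and $2^{-n'}W^*(p(z'))$ tend to zero. Fix $\theta>0$ with $\re W(z)\ge20\theta2^n$ and $\re W(z')\ge20\theta2^{n'}$, and let $\theta'$ be much smaller than $\theta$. We restrict $\alpha$ to a member of the ultrafilter on which these inequalities hold, $v(z)$ and $v(z')$ are within $\varepsilon$ of their limits, and
\begin{equation}\label{low}
W^*(p(z))<\theta'2^n,\qquad W^*(p(z'))<\theta'2^{n'}.
\end{equation}
Choose $b\preceq z$ and $b'\preceq z'$ with $\re W(b)=\theta2^n$ and $\re W(b')=\theta2^{n'}$. Let
\[
S_j:=\bigcup_{n_\alpha=j}\{w\in\overline\B\,;\ \rho(z_\alpha,w)<\delta(b_\alpha)\},
\]
and define $S'_j$ in the same way from $z'$, $b'$ and $n'$. If $\rho(z,w)\ge\delta(b)$, then $\rho(b,w)\le2\rho(z,w)$, and so $\re k(z,w)\le8\re k(b,w)$. Write $W=K\mu$. It follows that the part of $\mu$ outside $S_n$ contributes at most $8\theta2^n$ to $\re W(z)$, and likewise for $z'$.

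Suppose that $S_j\cap S'_j=\emptyset$ for all $j$. Then the contractive multipliers $m_j=\exp(-2^{-j}K(\mu|_{S_j}))$ satisfy $|m_n(z)|\le e^{-12\theta}$ and $|m_{n'}(z')|\ge e^{-8\theta}$, contrary to Lemma \ref{shell}.

Hence there are terms $z=x(s)$ and $z'=x'(s')$ of the two nets, possibly with different indices, for which $n=n'$ and $\rho(z,z')\le4\max(\delta(b),\delta(b'))$. Assume, say, that $\delta(b)\ge\delta(b')$. Set $u:=x(s(b)-R)$ and $u':=x'(s(b)-R)$, where $R=R(\gamma)$ is chosen by \eqref{hor} so that $\beta(u,u')\le\gamma$. If $\theta'$ is small enough, Harnack's inequality shows that $s(b)>R$ and that $\re W>\theta'2^n$ at $u$ and $u'$. By \eqref{low}, $p(z)\preceq u\preceq z$ and $p(z')\preceq u'\preceq z'$. So $|v(z)-v(z')|\le3\varepsilon$ by \eqref{vosc}, and the limits differ by at most $5\varepsilon$. This proves Theorem \ref{cont}. \qed

\section{Partition Lemmas}
Let $\gamma\le\frac1{20}$ and let $\N$ be a maximal $\gamma$-separated set. For a countable family $\mathcal S$ of subsets of $\B$ put
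\[
S_q:=\sup_{w\in\B}\ \sum\{(\diam P)^q\,;\ P\in\mathcal S,\ P\cap D(w,1)\ne\emptyset\}.
\]
The next lemma is a discrete form of the Federer--Fleming deformation \cite{FF}. Its proof combines random ball partitions \cite{CKR} with the Lov\'asz local lemma, as in \cite{GKL}.

\begin{Lm}\label{random}
There are $c_0,C>0$ depending only on $d$ and $\gamma$ with the following property. If $S_3\le c_0$, then there is a map $\alpha:\B\to\N$ such that $\beta(\alpha(u),u)\le2\gamma$ for all $u$, $\#\alpha(P)\le3$ for all $P\in\mathcal S$, and each $D(w,1)$ meets at most $CS_2$ sets $P\in\mathcal S$ with $\#\alpha(P)=3$.
\end{Lm}
\begin{proof}
Take $c_0\le\gamma^3$, so that $\diam P\le\gamma$. Enumerate $\N$ and choose independent radii $R_a$, uniformly distributed in $[\gamma,2\gamma]$. Let $\alpha(u)$ be the first $a$ with $\beta(u,a)<R_a$. Say that $a$ {\em cuts} $P$ if $|R_a-\beta(a,P)|<2\diam P$. If $\#\alpha(P)>q$, then the first $q$ elements of $\alpha(P)$ cut $P$.

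Only boundedly many points can cut a given $P$. So $P$ is cut by at least $q$ points with probability $\lesssim(\diam P)^q$. For $a\in\N$ let $N_q(a)$ be the number of such $P$ that meet $D(a,1)$. By Markov's inequality, the event
\[
\{N_3(a)\ge1\}\cup\{N_2(a)>C'S_2\}
\]
has probability $\lesssim c_0+1/C'$. It depends only on the radii at points of $D(a,2)$. By the local lemma, for small $c_0$ and large $C'$ any finite number of these events can be avoided simultaneously. They are open in the compact space $[\gamma,2\gamma]^{\N}$, so all of them can.
\end{proof}

\begin{Lm}\label{block}
Let $Z\subset\N$ satisfy \eqref{carl}. There are a number $T_1$, depending only on $d$, $\gamma$ and the constant in \eqref{carl}, and a map $b:\B\to\N$ such that
\[
\beta(b(u),u)\le T_1,\qquad\beta(b(u),[0,u])\le4\gamma,\qquad\#b(D(a,4))\le3\quad(a\in Z).
\]
\end{Lm}
\begin{proof}
For $t\ge R\ge4$ and $s\in\R$ let $\mathcal S(s,t,R)$ be the family of the sets $\pi_sD(a,R)$, where $a\in Z$ and $s(a)\ge s+t$. Such a set has diameter at most $C(R)e^{(s-s(a))/2}$. If $s>0$ and it meets $D(w,1)$, then $\rho(a,w)\le C(R)\delta(w)$ and $\delta(w)\asymp e^{-s}$. By \eqref{pack},
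\[
S_2\le C(R),\qquad S_3\le C(R)e^{-t/2}.
\]

Fix $R_0$ so that Lemma \ref{random} applies to all families $\mathcal S(s,R_0-4,4)$. Let $R_1$ be large, and for $j\ge0$ let $\alpha_j$ be the map obtained for $s=jR_1-R_0$. Choose numbers $t_j(e)\in[jR_1+9,(j+1)R_1-9]$, $e\in\N$, so that
\begin{itemize}
\item $|t_j(e)-t_j(e')|>8$ if $0<\beta(e,e')\le1$;
\item $|t_j(e)-s(a)|>4$ if $\alpha_j$ takes three values on the member of the family belonging to $a$, and $e$ is one of them.
\end{itemize}
For each $e$ this excludes a bounded number of intervals, with a bound independent of $R_1$. So the numbers can be chosen one after another if $R_1$ is large enough.

For $jR_1\le s(u)<(j+1)R_1$ put $q(u):=\alpha_j(\pi_{jR_1-R_0}u)$. Let $J(u):=j$ if $s(u)<t_j(q(u))$, and $J(u):=j+1$ otherwise. Let $a\in Z$. If $D(a,4)$ meets a sphere $\{s=jR_1\}$, then $J=j$ on $D(a,4)$. Otherwise the pair $(q,J)$ takes at most three values there. Indeed, either $q$ takes three values and determines $J$, or $q$ takes at most two values and at most one of them occurs with both values of $J$.

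We have $q(D(a,4))\subset D(a,R)$ with $R:=R_0+R_1+5$. Fix $R_2$ so that Lemma \ref{random} applies to all families $\mathcal S(s,R_2-4,R)$, and let $\alpha'_j$ be the map obtained for $s=jR_1-R_2$. Define
\[
b(u):=\alpha'_{J(u)}\bigl(\pi_{J(u)R_1-R_2}\,q(u)\bigr).
\]
In both cases above $\#b(D(a,4))\le3$. Moreover, $b(u)$ lies within $4\gamma$ of $\pi_{J(u)R_1-R_2}u$, which gives the other two assertions.
\end{proof}

\section{Approximation by Simplicial Complexes}
A map from a finite-dimensional simplicial complex to a Euclidean space is called {\em tame} if it is bounded and its restrictions to the simplices are equicontinuous in barycentric coordinates. Such a map is uniformly continuous in the $\ell^1$ metric of these coordinates. A tame map into $\R^m\setminus\{0\}$ is required, in addition, to be bounded away from $0$.

\begin{Th}\label{complex}
Let $F\in\M^N$ and $\varepsilon>0$. There are a finite-dimensional simplicial complex $\K$ with vertices in $\B$, a continuous map $\Phi:\B\to\K$, and a number $T\ge1$ with the following properties. Here $A(z)$ is the set of vertices of the smallest simplex containing $\Phi(z)$, and these simplices generate $\K$.
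\begin{itemize}
\item[(1)] The point $z$ and the set $A(z)$ lie in a closed convex set $C(z)$ with $\osc_{C(z)}F\le\varepsilon$.
\item[(2)] Either $\#A(z)\le4$, or $A(z)\subset D(w,T)$ for some $w$ with $|\nabla F(w)|\ge1/T$.
\item[(3)] For every tame $v$ on $\K$ the map $v\circ\Phi$ extends continuously to $X$.
\end{itemize}
The number $T$ depends only on $d$, $N$, $\varepsilon$ and an upper bound for the multiplier norms of the components of $F$.
\end{Th}
\begin{proof}
We use Section \ref{bes} with $\eta=\varepsilon/14$. Let $C(z)$ be the closed $8\gamma$-neighbourhood of the segment $\{u\preceq z\,;\,\tau(u)\ge\tau(z)-6\}$. It is convex, and $\osc_{C(z)}F\le\varepsilon$ if $\gamma$ is small.

Put $\ell_{-1}:=1$, $s_{-1}:=0$, $p_{-1}:=0$ and $\Delta_\lambda:=s_\lambda-s_{\lambda-1}$. For $x\in O_{\lambda+1}$ let $Q_\lambda(x)$ be the closed $\sigma$-ball about $x$ of radius
\[
r_\lambda(x):=\frac{\ell_\lambda(x)^{1/6}\ell_{\lambda+1}(x)^{5/6}}{2L}=\frac{\ell_{\lambda+1}(x)\,e^{\Delta_{\lambda+1}(x)/12}}{2L}.
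\]
For $\lambda\ge0$ the functions $\ell_\lambda$ and $\ell_{\lambda-1}$ stay on $Q_\lambda(x)$ between $\frac12$ and $\frac32$ times their values at $x$. So $|\Delta_\lambda-\Delta_\lambda(x)|<3$ there, and $p_\lambda(Q_\lambda(x))\subset D(p_\lambda(x),3)$.

\smallskip
{\em Step 1: indices of small capacity.} Let $\theta\in(0,\frac12)$ be small, and let $i=(a,\lambda)$ satisfy $c_i<\theta\delta(a)$. Write $P_i=K\mu$, where $\mu$ has mass at most $c_i$. Consider the points $x\in O_{\lambda+1}$ with $\beta(p_\lambda(x),a)\le\gamma$. For each of them $z:=p_{\lambda+1}(x)\in E_i$, so
\[
1\le\int\frac{d\mu(w)}{\rho(z,w)}=\int_{\delta(z)}^\infty\mu\{\rho(z,\cdot)\le r\}\,\frac{dr}{r^2}.
\]
The range $r\ge\delta(a)$ contributes less than $\frac12$. Hence for some $r\ge\delta(z)\ge\ell_{\lambda+1}(x)^2$
\[
\mu\{\rho(z,\cdot)\le r\}\ge\tfrac18r^{5/4}\delta(a)^{-1/4}.
\]
Apply Vitali's covering argument to these sets. We obtain countably many of our points $x_j$, and numbers $u_j$ (the selected values of $r/\delta(a)$), such that $\sum u_j^{5/4}\le8\theta$ and every $x$ under consideration satisfies
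\[
\sigma(x,x_j)+\ell_{\lambda+1}(x)\lesssim(u_j\delta(a))^{1/2}\qquad\text{for some }j.
\]
Then $Q_\lambda(x)$ lies in the $\sigma$-ball about $x_j$ of radius $C\delta(a)^{1/2}u_j^{5/12}$. By \eqref{hor} and the Lipschitz property of $\ell_\lambda$, the image of this ball under $p_\lambda$ lies in $D(a,1)$ and has diameter $\lesssim u_j^{5/12}$.

For fixed $\lambda$ the family of all these images, over all such $a$, has $S_3\lesssim\theta$. We fix $\theta$ so that Lemma \ref{random} applies, and denote the resulting map by $\alpha_\lambda$.

\smallskip
{\em Step 2: labels.} By Lemma \ref{pot}(1) the set $Z:=\{a_i\,;\,c_i\ge\theta\delta(a_i)\}$ satisfies \eqref{carl}. Let $b$ and $T_1$ be given by Lemma \ref{block}, and let $T_0>T_1+1$ be large. Put $\omega_{-1}:=0$, and for $\lambda\ge0$ and $x\in O_\lambda$ put
\[
\omega_\lambda(x):=\begin{cases}\alpha_\lambda(p_\lambda(x))&\text{if }\Delta_\lambda(x)\le T_0,\\ b(\alpha_\lambda(p_\lambda(x)))&\text{if }\Delta_\lambda(x)>T_0.\end{cases}
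\]
This point lies within $6\gamma$ of $[p_{\lambda-1}(x),p_\lambda(x)]$ and within $T_1+1$ of $p_\lambda(x)$. Moreover,
\begin{equation}\label{three}
\#\omega_\lambda(Q_\lambda(x))\le3\qquad\text{if }x\in O_{\lambda+1}\text{ and }\Delta_\lambda(x)>T_0+3 .
\end{equation}
To see this take $a\in\N$ within $\gamma$ of $p_\lambda(x)$. If $a\notin Z$, use Step 1. If $a\in Z$, use Lemma \ref{block} and the inclusion $\alpha_\lambda(p_\lambda(Q_\lambda(x)))\subset D(a,4)$.

If $\Delta_\lambda(x)\le T_0$, put $\omega'_\lambda(x):=\omega_{\lambda-1}(x)$. On the set $\{\Delta_\lambda>T_0\}$ choose one point $y$ in each fibre of $\omega_\lambda$, and put $\omega'_\lambda(x):=\omega_{\lambda-1}(y)$ for all $x$ in that fibre. Here $\beta(p_\lambda(x),p_\lambda(y))\le2T_1+2$, so $\sigma(x,y)\le C\ell_\lambda(x)$ with $C$ independent of $T_0$. We fix $T_0$ so large that
\begin{equation}\label{base}
\sigma(x,y)\le\gamma\,r_{\lambda-1}(x)/20 .
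\end{equation}

Choose $\vartheta:\N\to[0,\frac16]$ with finitely many values, taking different values at distinct points within distance $2T_1+10$. For $z=x(s)$ let $t:=\tau(z)-3$ and $\lambda:=\lfloor t\rfloor+1$. If $\lambda<0$, put $\omega(z):=0$. Otherwise $x\in O_{\lambda+1}$, and we put
\[
\omega(z):=\begin{cases}
\omega_{\lambda-1}(x)&\text{if }\ \lambda-1\le t<\lambda-\frac23,\\
\omega'_\lambda(x)&\text{if }\ \lambda-\frac23\le t<\lambda-\frac13+\vartheta(\omega_\lambda(x)),\\
\omega_\lambda(x)&\text{if }\ \lambda-\frac13+\vartheta(\omega_\lambda(x))\le t<\lambda .
\end{cases}
\]

\smallskip
{\em Step 3: the map $\Phi$.} For $j\ge0$ and $y\in O_j$ let
\[
\chi_{j,y}(x(s)):=\min\bigl(1,(\tau(x(s))-j-\tfrac12)_+\bigr)\Bigl(1-\frac{\sigma(x,y)}{\ell_j(y)}\Bigr)_+,
\]
and define the pseudometric
\[
\mathfrak d(z,z'):=|\tau(z)-\tau(z')|+\sup_{j,y}|\chi_{j,y}(z)-\chi_{j,y}(z')|.
\]
If $\chi_{j,y}(x(s))\ne0$, then $e^{-s/2}\le\ell_j(x)\le(L+1)\ell_j(y)$. So by \eqref{hor}, $\mathfrak d(z,z')\to0$ uniformly as $\beta(z,z')\to0$. Also $\mathfrak d(a,z)\le2(\tau(z)-\tau(a))$ for $a\preceq z$. By Lemma \ref{tau}(2) and Theorem \ref{cont}, every bounded $\mathfrak d$-uniformly continuous function extends continuously to $X$.

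Fix $\kappa\in(0,\gamma/(40L)]$, smaller than half of every positive difference of values of $\vartheta$. Let the barycentric coordinates of $\Phi(z)$ be proportional to
\[
\bigl(\kappa/4-\mathfrak d(z,\omega^{-1}(a))\bigr)_+,\qquad a\in\omega(\B).
\]
We check (1) and (2) below. They show that $\#A(z)$ is bounded and that $\Phi$ locally involves finitely many vertices. So $\Phi$ is continuous and is $\mathfrak d$-Lipschitz in the $\ell^1$ metric, which gives (3).

\smallskip
{\em Step 4: verification of (1) and (2).} Let $z=x(s)$, $t$ and $\lambda$ be as above. Each element of $A(z)$ equals $\omega(z')$ for some $z'=x'(s')$ with $\mathfrak d(z,z')<\kappa/4$. If $\lambda<0$, then $A(z)=\{0\}$ and there is nothing to prove. Otherwise, using $\chi_{\lambda+1,x}$ we find
\[
|\tau(z)-\tau(z')|<\kappa,\qquad\sigma(x,x')\le\kappa\ell_{\lambda+1}(x).
\]
Together with \eqref{base} this shows that
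\begin{equation}\label{near}
\omega(z')=\omega_j(y),\quad\text{where }j\in\{\lambda-1,\lambda\}\text{ and }\sigma(x,y)\le\gamma\,r_j(x)/8 .
\end{equation}
For $j=-1$ this point is $0\in C(z)$. For $j\ge0$ it lies within $6\gamma$ of some $y(s'')$ with $s_{j-1}(y)\le s''\le s_j(y)$. By \eqref{hor}, $\beta(x(s''),y(s''))\le\gamma$. Hence $\tau(z)-6\le\tau(x(s''))<\tau(z)$, which proves (1).

For every $j\ge0$ with $x\in O_j$, the oscillation of $F$ on $[p_{j-1}(x),p_j(x)]$ is at least $\eta/2$. This follows from \eqref{surf} and Lemma \ref{tau}(2) if $j\ge1$, and from the positivity of $\tau$ beyond $p_0(x)$ if $j=0$. So, if $\Delta_j(x)\le T_0+3$, this segment contains a point where $|\nabla F|\ge\eta/(2T_0+6)$.

If $\Delta_\lambda(x)\le T_0+3$, this remark and \eqref{near} give the second alternative in (2). Assume that $\Delta_\lambda(x)>T_0+3$.

Suppose $t\ge\lambda-\frac12$. Then $\omega(z')$ is $\omega_\lambda(x')$ or $\omega'_\lambda(x')$. By \eqref{three} the first of these takes at most three values, and it determines the second. By the choice of $\vartheta$ and $\kappa$, both options occur for at most one of these values. So $\#A(z)\le4$.

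Suppose $t<\lambda-\frac12$. Then $A(z)\subset\omega_{\lambda-1}(Q_{\lambda-1}(x))$. If $\lambda=0$ or $\Delta_{\lambda-1}(x)>T_0+3$, this set has at most three elements. Otherwise the remark with $j=\lambda-1$ gives the second alternative in (2).
\end{proof}

By $\Psi:\K\to\B$ we denote the map sending a point to the Riemannian centre of mass of the vertices, weighted by its barycentric coordinates. It is continuous, and it maps each simplex into every closed convex set containing its vertices. By homogeneity it is equicontinuous on simplices whose vertex sets have bounded diameter.

\section{Andreotti--Frankel-type Lemma}\label{AF}
\begin{Lm}\label{FU}
For every Carleson set $U$ there is a tuple $F_U$ of multipliers such that $|F_U(z)-F_U(z')|\ge\frac12$ whenever $z\in U$ and $\beta(z,z')=1$.
\end{Lm}
\begin{proof}
Split a maximal $1$-separated subset of $U$ into finitely many $10$-separated classes. Fix a class and a pair $(u,u')$ with $u\in D(0,1)$ and $\beta(u,u')=1$. By (B) some multiplier equals $0$ at $\varphi_b(u)$ and $1$ at $\varphi_b(u')$ for all $b$ in the class. Being Lipschitz, it gives a difference of at least $\frac12$ for all nearby pairs. The set of pairs is compact.
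\end{proof}

Fix $g\in\M$ with $|g|\le1$, and $\varepsilon\in(0,\frac12)$. The ball covers a compact manifold isometrically \cite{Bo}. Lifting a fine smooth triangulation of it, we get a triangulation of $\B$ whose simplices have diameter at most $1$ and on each of which $\osc g\le\varepsilon$. A ball of given radius meets boundedly many simplices, and a map on a subcomplex is tame if and only if it is bounded and $\beta$-uniformly continuous.

Let $Y_t$ be the union of the closed simplices that meet $\{|g|\le t\}$. Thus $|g|\le t+\varepsilon$ on $Y_t$. For a subcomplex $U$, let $C^k(U,t)$ be the group of finitely supported integer $k$-cochains on $U$ that vanish on $U\cap Y_t$. The coboundary operator is denoted by $\dd$.

\begin{Lm}\label{local}
For every Carleson subcomplex $U$ there is a Carleson subcomplex $U^+\supset U$ with the following property. For all $t,R>0$ there is $R^+$ such that, if $k>d$, $a\in\B$, and $c\in C^k(U^+,t+4\varepsilon)$ is a cocycle supported in $D(a,R)$, then $c|_U=\dd c'$ for some $c'\in C^{k-1}(U,t)$ supported in $D(a,R^+)$.
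\end{Lm}
\begin{proof}
Let $T$ be the number from Theorem \ref{complex} for $\varepsilon$ and for tuples with the same length and norm bound as $F_0:=(g,F_U)$. Let $U^+$ be the union of the simplices that come within distance $T$ of $U\cup\{|\nabla F_0|\ge1/(2T)\}$. It is Carleson by Corollary \ref{grad}. Transporting all data by $\varphi_a$, we may assume that $a=0$. The bounds below do not depend on $a$.

\smallskip
{\em Step 1: a multiplier that is small on a shell.} Let $Z$ be a maximal $1$-separated subset of $U$. By \eqref{pack}, $\sum_Z\delta(b)\le C$. Among any $M$ consecutive shells $\{10j\le s<10j+10\}$ beyond radius $R$, one therefore contributes at most $C/M$ to this sum. Let $P:=A\sum\delta(b)k_b$, the sum being taken over the points of $Z$ in this shell, and let $R':=10j+3$. We first choose $A=A(t)$ and then $M$. Since $|P(z)|\le AC/(M\delta(z))$, the contractive multiplier $\theta:=e^{-P}$ can be made to satisfy
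\begin{gather*}
|\theta|\le t\quad\text{on }U\cap\{R'\le s\le R'+3\},\\
|\theta-1|\le\varepsilon\ \text{ and }\ |\nabla\theta|\le\tfrac1{2T}\quad\text{on }D(0,R+T+1).
\end{gather*}
Set $G:=g\theta$ and $\Omega_j:=\{|G|\le t+j\varepsilon\}$.

\smallskip
{\em Step 2: extension of the cocycle to the ball.} Let $U^\sharp$ be the union of $U^+$ and all simplices that miss $D(0,R)$. Extended by zero, $c$ is a cocycle on $U^\sharp$. A simplex meeting both $D(0,R)$ and $\Omega_3$ lies in $Y_{t+4\varepsilon}$. So $c$ vanishes on all faces of simplices meeting $\Omega_3$, and defines a singular cohomology class
\[
[c]\in H^k(U^\sharp,U^\sharp\cap\Omega_3).
\]

Apply Theorem \ref{complex} to $F:=(G,F_U)$. Let $\K_0$ consist of the simplices that $\Psi$ maps into $U^\sharp$. It contains all simplices of dimension greater than $3$. Indeed, the image of such a simplex lies in a ball $D(w,T)$ with $|\nabla F(w)|\ge1/T$. If $s(w)\le R+T+1$, then $|\nabla F_0(w)|\ge1/(2T)$ and the ball lies in $U^+$. Otherwise the ball misses $D(0,R+1)$.

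Let $\cL$ be the subcomplex generated by the $A(z)$ with $z\in\Omega_2$. Then $\Psi(\cL)\subset\Omega_3$. Since $k+1\ge4$, we have $H^{k+1}(\K,\K_0\cup\cL)=0$. So the class $\Psi^*[c]\in H^k(\K_0,\K_0\cap\cL)$ extends to $(\K,\cL)$. Pulling an extension back by $\Phi$ we get a class
\[
\tilde c\in H^k(\B,\Omega_2).
\]
For $z\in U$, Lemma \ref{FU} and convexity give $C(z)\subset D(z,1)\subset U^+$. Hence $\Phi(U)\subset\K_0$, and the geodesics from $z$ to $\Psi(\Phi(z))$ form a homotopy of maps of pairs $(U,U\cap\Omega_2)\to(U^\sharp,U^\sharp\cap\Omega_3)$. Thus $\tilde c$ and $[c]$ have the same restriction to $(U,U\cap\Omega_2)$.

\smallskip
{\em Step 3: Morse theory.} Let $U_1$ be the finite complex generated by the simplices of $U$ that meet $D(0,R'+1)$. Add to $|G|^2$ a small multiple of $|z|^2$ and a convex increasing function of $|z|^2$ that vanishes on $U_1$ and tends to infinity at the sphere. After a small perturbation we obtain a strictly plurisubharmonic Morse exhaustion of $\B$ with a regular sublevel set $\Omega$ such that
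\[
U_1\cap\Omega_1\subset\Omega\subset\Omega_2 .
\]
All its critical points have index at most $d$ \cite{AF}, so $H^k(\B,\Omega)=0$. Therefore $[c]$ restricts to zero on $(U_1,U_1\cap\Omega_1)$.

The simplices of $U_1$ lying in $Y_t$ or in $\{R'\le s\le R'+3\}$ are contained in $\Omega_1$. So $c=\dd c'$ on $U_1$ for a cochain $c'$ vanishing on these simplices. Extend $c'$ to $U$ by zero. If a simplex of $U$ is not in $U_1$, then its faces belonging to $U_1$ lie in the shell. Hence $c=\dd c'$ on all of $U$. The support of $c'$ lies in $D(0,R'+2)$, and $R'\le R+10M+13$.
\end{proof}

Note that the loss $4\varepsilon$ does not depend on $U$.

\begin{Cor}\label{bounded}
For every Carleson subcomplex $U$ there is a Carleson subcomplex $U'\supset U$ with the following property. Let $k>d$ and $t>0$. Let $c$ be a $k$-cocycle on $U'$, of arbitrary support, that takes finitely many values in an abelian group and vanishes on $Y_{t+8d\varepsilon}$. Then $c|_U$ is the coboundary of a cochain that takes finitely many values and vanishes on $Y_t$.
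\end{Cor}
\begin{proof}
Put $U_0:=U$, $U_{j+1}:=U_j^+$, $U':=U_{2d}$ and $C_j^k:=C^k(U_j,t+4j\varepsilon)$. Starting from $h_{2d+1}:=0$, we construct homomorphisms $h_k:C^k_{2d}\to C^{k-1}_{k-1}$ for $k=2d,\dots,d+1$ such that
\begin{equation}\label{homot}
\dd h_ke+h_{k+1}\dd e=e\qquad\text{on }U_{k-1}.
\end{equation}
We require that for the basis cochain $e$ of a simplex, $h_ke$ is supported within bounded distance of this simplex and has bounded coefficients.

Given $h_{k+1}$, the cochain $e-h_{k+1}\dd e$ is a cocycle in $C^k_k$ with these two properties. Lemma \ref{local} supplies a solution $h_ke$ of \eqref{homot} with the required support. Up to relabelling of simplices, only finitely many integer linear systems occur here. So the solutions can be chosen with bounded coefficients.

By these two properties the $h_k$ act on cochains with arbitrary supports and coefficients, preserve finiteness of the set of values, and still satisfy \eqref{homot}. Take $h_kc$.
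\end{proof}

\begin{Proposition}\label{ext}
Let $2n>d$, $f\in\M^n$, $g\in\M$, $|g|\le1$ and $0<t_0\le1$. Suppose that $|f|\ge t_0$ wherever $|g|\le t_0$. Then on every Carleson set there is a bounded, $\beta$-uniformly continuous map $v_0$ into $\Co^n$ which is bounded away from $0$ and equals $f$ wherever $|g|\le t_0/2$.
\end{Proposition}
\begin{proof}
Take $\varepsilon:=t_0/(40d^2)$ and $t:=t_0-\varepsilon$. Then $f:Y_t\to\Co^n\setminus\{0\}$ is tame. Enclose the given set in a Carleson subcomplex, and enlarge it $2d$ times by Corollary \ref{bounded}. Call the result $U$.

A precompact family of null-homotopic maps from the boundary of a simplex to $\Co^n\setminus\{0\}$ has a precompact family of extensions: choose a finite net and use linear homotopies. Since $\Co^n\setminus\{0\}$ is $(2n-2)$-connected, $f|_{U\cap Y_t}$ therefore extends tamely over the $(2n-1)$-skeleton of $U$.

Suppose it has been extended tamely over the $(k-1)$-skeleton, where $2n\le k\le2d$. The obstruction is a $k$-cocycle with values in $\pi_{k-1}(S^{2n-1})$ that vanishes on $Y_t$. By tameness it takes finitely many values. Pass to the next smaller subcomplex and decrease $t$ by $8d\varepsilon$. By Corollary \ref{bounded} the obstruction becomes the coboundary of a cochain with finitely many values that vanishes on $Y_t$. Alter the map on the $(k-1)$-simplices by fixed representatives of these values. It remains tame and its obstruction vanishes, so it extends tamely over the $k$-skeleton.

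After at most $2d$ steps we are done, and $t\ge t_0-\varepsilon-16d^2\varepsilon\ge t_0/2$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{dim}}
\begin{Lm}\label{final}
Let $m\ge4$, $f\in C(X;\R^m)$, $g\in C(X)$ and $t_0>0$, and let $|f|\ge t_0$ wherever $|g|\le t_0$. Suppose that on every Carleson set there is a bounded, $\beta$-uniformly continuous map $v_0$ into $\R^m$ which is bounded away from $0$ and equals $f$ wherever $|g|\le t_0/2$. Then $f|_{\{g=0\}}$ extends to a continuous map $X\to\R^m\setminus\{0\}$.
\end{Lm}
\begin{proof}
Choose $F$ and $\varepsilon$ so that $f$ and $g$ oscillate by at most $t_0/10$ on every set where $\osc F\le\varepsilon$, and apply Theorem \ref{complex}. Let $y:\K\to\R^m$ be affine on simplices and equal to $f$ at the vertices. Then $|y-f\circ\Psi|\le t_0/10$ and $|y\circ\Phi-f|\le t_0/10$.

Let $\K_0$ be generated by the $A(z)$ with more than four vertices, and $\cL$ by the $A(z)$ with $|g(z)|\le t_0/10$. By Corollary \ref{grad} the set $\Psi(\K_0)$ is Carleson; let $v_0$ be the corresponding map. Take a continuous $\chi:\R\to[0,1]$ equal to $1$ on $[0,t_0/5]$ and to $0$ on $[t_0/2,\infty)$. Define
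\[
v:=v_0\circ\Psi+\chi(|g\circ\Psi|)\,(y-f\circ\Psi)\ \text{ on }\K_0,\qquad v:=y\ \text{ on }\cL .
\]
The definitions agree on $\K_0\cap\cL$, and $v$ is a tame map into $\R^m\setminus\{0\}$. The remaining simplices have dimension at most $3$, and $\R^m\setminus\{0\}$ is $2$-connected. So $v$ extends to a tame map $\K\to\R^m\setminus\{0\}$.

By Theorem \ref{complex}(3), $v\circ\Phi$ extends to a continuous map $X\to\R^m\setminus\{0\}$. It differs from $f$ by at most $t_0/10$ on $\B\cap\{|g|<t_0/10\}$, and hence, by density, on $\{g=0\}$. So the two maps are homotopic on $\{g=0\}$ as maps into $\R^m\setminus\{0\}$. Borsuk's homotopy extension theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $n=\lfloor d/2\rfloor+1$, so that $2n>d$ and $2n\ge4$. Let $(f,g)\in\M^n\times\M$ be unimodular; we may assume that $|g|\le1$. For small $t_0$ we have $|f|\ge t_0$ on $\{\xi\in X\,;\,|g(\xi)|\le t_0\}$. By Proposition \ref{ext}, Lemma \ref{final} and (C), the tuple is reducible.

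For the lower bound we use the example familiar from the ball algebra. Let $1\le m\le d/2$ and
\[
f=(z_1,\dots,z_m),\qquad g=1-4\sum_{j=1}^mz_jz_{m+j}.
\]
The tuple $(f,g)$ is unimodular. The function $g$ vanishes on the boundary of the cell $\{(u,\bar u,0)\,;\,u\in\Co^m,\ |u|\le\frac12\}\subset\B$, and $f=u$ there. By Brouwer's theorem every map $f+gh$ has a zero in this cell. So $(f,g)$ is not reducible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dim}]
Since $X$ contains a closed ball of $\R^{2d}$, we have $\dim X\ge2d$. For the opposite inequality we must extend to $X$ any continuous map from a closed subset of $X$ into $S^{2d}$. Extend it first to $f\in C(X;\R^{2d+1})$, and put $g:=(1-|f|)_+$ and $t_0:=\frac12$.

Both $f$ and $g$ are $\beta$-uniformly continuous. Take a triangulation as in Section \ref{AF} with $\osc g\le\frac14$ on each simplex. On the simplices meeting $\{g\le\frac14\}$ the map $f$ is a tame map into $\R^{2d+1}\setminus\{0\}$. This space is $(2d-1)$-connected, so the map extends tamely to $\B$. Thus Lemma \ref{final} applies. Normalizing the map it provides, we obtain the required extension $X\to S^{2d}$.
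\end{proof}

\end{document}
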